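\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{citedtheorem}[theorem]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
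\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Std}{\mathrm{Std}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Gaussian Moments of Metaplectic Theta Coefficients]{Gaussian Moments of Fourier Coefficients of Metaplectic Theta Functions over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We study the Fourier coefficients at primes of the theta function on the $n$-fold metaplectic cover of $\mathrm{GL}_2$ over $\F_q(T)$, which are left undetermined by Hecke theory. For $n=5$ and for all $n \geq 7$, we prove that their normalized moments, up to any prescribed order, converge to those of a complex Gaussian variable. Here $q$ is fixed and sufficiently large, the degree of the primes tends to infinity, and the error term has a power saving. We deduce a Sato--Tate law as $q$ and the degree tend to infinity at arbitrary relative speed. The main step is a computation, in a linear range of degrees, of the homology of braid groups with coefficients in mixed tensor powers of Jones representations.
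\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $n \geq 3$ be an integer. Over a global field containing enough roots of unity, the \textit{theta function of order $n$} is a residue of Kubota's Eisenstein series on the $n$-fold metaplectic cover of $\mathrm{GL}_2$ \cite{Ku69,KP84}. Its Fourier coefficients $\tau(m)$ are residues of Dirichlet series of Gauss sums of order $n$. For $n=3$, Patterson showed that they are essentially cubic Gauss sums \cite{P77}. For $n \geq 4$, the Hecke relations no longer determine $\tau(\pi)$ at a prime $\pi$, and one is led to the following analogue of the Sato--Tate problem.

\begin{question}\label{Q:main}
 How are the coefficients $\tau(\pi)$ distributed as $\pi$ runs over the primes?
\end{question}

We address this question over the field $\F_q(T)$.

\subsection{Theta coefficients}

The determination of $\tau(m)$ for $n \geq 4$ is a long-standing problem, see the discussion in \cite{DDHL23}. The special orders $4$ and $6$ are the subject of precise conjectures and of numerical work \cite{EP92,CFH12,BH13}. The function field theory is due to Hoffstein \cite{H92} and Patterson \cite{P07,P14}. The Rankin--Selberg method gives access to the mean square over all indices $m$, as in the recent work of de Faveri, Dunn, and Hoffstein \cite{FDH26}. It does not isolate prime indices, and it does not reach higher moments. For $n=5$ and $n \geq 7$, we know of no earlier asymptotic formula for a higher moment of $|\tau(\pi)|$ over a fixed global field.

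On the geometric side, Sawin expressed the coefficients of a large class of Dirichlet series as Frobenius traces on perverse sheaves \cite{S22}. Sheaves of this kind had been related to quantum groups by Bezrukavnikov, Finkelberg, and Schechtman \cite{BFS98}, and to Nichols algebras by Kapranov and Schechtman \cite{KS20}. The resulting dictionary is developed by Sawin and Whitehead \cite{SW25}. In rank one, it turns Question~\ref{Q:main} into a question about the Jones representations of the braid group $B_d$, where $d = \deg \pi$.

\subsection{Homology of braid groups}

If $d$ is fixed and $q \to \infty$, Deligne's equidistribution theorem reduces such a question to the computation of a monodromy group. The analogue of the problem over number fields is the opposite regime, in which $q$ is fixed and $d \to \infty$. There, one has to compute the twisted homology of $B_d$ in a range of degrees that grows linearly with $d$.

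This was done for Hurwitz spaces by Ellenberg, Venkatesh, and Westerland \cite{EVW16}, who proved stability, and by Landesman and Levy \cite{LL25}, who found the stable values. It was done for polynomial functors of the integral Burau representation in \cite{BDPW23,MPPR24}. For tensor powers of a braided vector space, Ellenberg and Shusterman proved a vanishing theorem under the assumption that $H_0$ eventually vanishes \cite{ES26}, and Ma improved its range \cite{Ma26}. The representations that govern the moments of $|\tau(\pi)|$ have exponential dimension, infinite image, and non-zero $H_0$, so they are not covered by these results.

\subsection{Main constructions and results}

Let $q \equiv 1 \pmod{2n}$. Fix a character $\chi$ of $\F_q^\times$ of order $n$, extended by $\chi(0)=0$, and a non-trivial additive character $\psi$ of $\F_q$. For monic $m,c \in \F_q[T]$, set
\[
 g(m,c) := \sum_{f \bmod c} \chi(\Res(c,f)) \, \psi(\res(mf/c)),
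\]
where $\Res(c,f) = \prod_{c(z)=0} f(z)$, and $\res$ is the coefficient of $T^{-1}$ in the expansion at infinity. The completed Kubota series is
\begin{equation}\label{E:Kubota}
 \sum_{k \geq 0} S_k(m) u^k := \frac{1}{1-q^nu^n} \sum_{c \text{ monic}} g(m,c) u^{\deg c}.
\end{equation}
Its product with $1-q^{n+1}u^n$ is a polynomial \cite{H92,P07}. Hence, for $i \in \Z/n\Z$, the number
\[
 \tau(m,i) := q^{-k(1+1/n)} S_k(m) \qquad (k \equiv i \bmod n, \quad k \text{ large})
\]
does not depend on $k$. These residues are the Fourier coefficients of the theta function, up to non-zero factors that depend on $m$ only through its degree.

We say $i$ is \textit{admissible} for $d$ if $2i \not\equiv d+1 \pmod n$. Otherwise, $\tau(m,i)$ vanishes for all squarefree $m$ of degree $d$, see Proposition~\ref{P:model}. We denote by $\mathbb{E}_d$ the average over monic irreducible polynomials $\pi$ of degree $d$, and we set
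\[
 \sigma_{d,i} := \left( \mathbb{E}_d \, |\tau(\pi,i)|^2 \right)^{1/2}.
\]

\begin{theorem}\label{T:main}
 Let $n=5$ or $n \geq 7$, and let $K \geq 1$. There exist $C,\delta>0$, depending only on $n$ and $K$, with the following property. For all $q \geq C$, all $d \geq C$, and every admissible $i$, we have $\sigma_{d,i}>0$, and
 \[
  \left| \frac{\mathbb{E}_d \, \tau(\pi,i)^a \, \overline{\tau(\pi,i)}^{\,b}}{\sigma_{d,i}^{a+b}} - a! \, \delta_{a,b} \right| \leq q^{-\delta d}
  \qquad \text{for all } 0 \leq a,b \leq K.
 \]
 The same holds if primes are replaced throughout by monic squarefree polynomials.
\end{theorem}

Here $\delta_{a,b}$ is the Kronecker symbol. The numbers $a! \, \delta_{a,b}$ are the moments of the standard complex Gaussian measure, and the resulting Sato--Tate law is Corollary~\ref{C:Sato-Tate}. The proof has three steps.
\begin{enumerate}
 \item We write $\tau(m,i)$ as a Frobenius trace on a local system whose monodromy is a Jones representation, see Proposition~\ref{P:model}. This step is preparatory. It specializes the dictionary recalled above, with the help of Martel's homological model for Verma modules \cite{M20}.
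 \item We prove that, in a linear range, only invariant vectors contribute to the homology of $B_d$ with coefficients in mixed tensor powers of a Jones representation. This remains true after the twists that detect irreducible polynomials, see Theorem~\ref{T:vanishing}.
 \item We apply the Grothendieck--Lefschetz trace formula.
\end{enumerate}

Let us point out the limits of the result. The lower bound on $q$ depends on $K$, so we do not obtain an exact limiting distribution for any single $q$. We normalize by $\sigma_{d,i}$ without evaluating it. The orders $3$, $4$, and $6$ are excluded, since the corresponding Jones representations have finite projective image.

\subsection{Structure of the paper}

Section~\ref{S:model} contains the homological model for theta coefficients, and Section~\ref{S:homology} contains the vanishing theorem. Apart from the notation of Section~\ref{S:Jones}, they are independent of each other. Theorem~\ref{T:main} is proved in Section~\ref{S:moments}. Two elementary computations with Gauss sums are postponed to Appendix~\ref{A:Gauss}.

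\section{Homological model for theta coefficients}\label{S:model}

In this section, we construct a perverse sheaf whose trace function gives the coefficients of the series~\eqref{E:Kubota}, and we compute its cohomology. We fix a prime $\ell \nmid q$ and an isomorphism $\Ql \cong \C$.

\subsection{Jones representations}\label{S:Jones}

Let $\xi$ be a primitive $2n$th root of unity, and let $V_0,\ldots,V_{n-2}$ be the simple modules of quantum $\mathfrak{sl}_2$ at $\xi$ of dimensions $1,\ldots,n-1$. There is a decomposition
\begin{equation}\label{E:tilting}
 V_1^{\otimes d} \cong Q_d \oplus \bigoplus_{\substack{0 \leq j \leq n-2 \\ j \equiv d \bmod 2}} V_j \otimes M_{d,j},
\end{equation}
where $Q_d$ is a sum of projective tilting modules, and is therefore free over $\C[F]/(F^n)$, see \cite{AP95}. Discarding projective modules gives a braided fusion category $\calC$, which is unitary for $\xi = e^{\pi \sqrt{-1}/n}$. Up to a character of $B_d$, the spaces $M_{d,j} = \Hom_\calC(V_j,V_1^{\otimes d})$ are the \textit{Jones representations}. Their dimensions are at most $2^d$, and tend to infinity with $d$ when $n \geq 4$.

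\begin{citedtheorem}[{Freedman--Larsen--Wang \cite[Theorem~0.1]{FLW02}}]\label{T:FLW}
 If $n=5$ or $n \geq 7$, and $d \geq 5$, then the closure of the image of $B_d$ in the unitary representation $\bigoplus_j M_{d,j}$ contains $\prod_j \mathrm{SU}(M_{d,j})$.
\end{citedtheorem}

We also need a homological description of $V_1^{\otimes d}$. Let $Z = \{ \operatorname{Re} z \leq 0 \}$, and let $Z^\circ$ be obtained from $Z$ by removing $d$ interior points. Equip the unordered configuration space $\Conf_k(Z^\circ)$ with the rank one local system with monodromy
\begin{equation}\label{E:monodromy}
 -\xi^{-2} \text{ along a half twist}, \qquad \xi^2 \text{ around a puncture},
\end{equation}
and let $\calH_k$ be its $k$th Borel--Moore homology. Adding $j$ points on a line parallel to $\partial Z$ defines, after rescaling by a monomial, an operator $F^{(j)}$ on $\calH = \bigoplus_k \calH_k$.

\begin{citedtheorem}[{Martel \cite[Theorems~1--3]{M20}}]\label{T:Martel}
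 The operators $F^{(j)}$ are the divided powers of the generator $F$ for an action of quantum $\mathfrak{sl}_2$ on $\calH$. This module is the $d$th tensor power of the integral Verma module of highest weight $1$. The basis vector $v_{k_1} \otimes \cdots \otimes v_{k_d}$ corresponds, up to a monomial, to the class of configurations with $k_r$ points on a ray from the $r$th puncture to infinity. The natural action of $B_d$ is given by the R-matrix.
\end{citedtheorem}

The theorem holds over a Laurent polynomial ring, so it applies at roots of unity. In this form of the Verma module, $Fv_0$ is a non-zero multiple of $v_1$, and $Fv_1 = 0$. Thus $v_0$ and $v_1$ span a submodule isomorphic to $V_1$.

\subsection{A perverse sheaf}\label{S:sheaf}

Let $\A^k$ be the space of monic polynomials $c$ of degree $k$, and let $\Conf_d$ be the space of monic squarefree polynomials $m$ of degree $d$. On the open subset of $\A^k \times \Conf_d$ where $c$ is squarefree and prime to $m$, consider the rank one local system
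\[
 \calL := \mathrm{sgn} \otimes \calL_\chi \left( \Res(c,c')/\Res(c,m) \right).
\]
Here $\mathrm{sgn}$ is the sign of the permutation of the roots of $c$, and $\calL_\chi$ is the Kummer sheaf. Over $\F_q$, we twist $\calL$ by the geometrically constant sheaf with Frobenius eigenvalue $(-G_1)^k$, where $G_r := \sum_x \chi(x)^r \psi(x)$. By Lemma~\ref{L:product} and the Hasse--Davenport relation, the trace function of $\calL[k]$ is $g(m,c)$.

Let $\calP$ be the intermediate extension of $\calL[k+d]$, shifted by $[-d]$, and let $\calP_m$ be its restriction to $\A^k \times \{m\}$.

\begin{remark}\label{R:comparison}
 We use the standard comparison with characteristic zero. After ordering the roots of $c$ and $m$, the complex $\calP$ is the sign-isotypic part of the direct image of the intermediate extension of a Kummer sheaf from the complement of the hyperplanes $z_r = z_s$ and $z_r = m_s$. All this is defined over $\Z[\mu_n,1/n\ell]$, apart from the constant twist. Along each stratum, the arrangement is locally a product with a central arrangement, and blowing up strata makes it a relative normal crossings divisor. Moreover, each stratum has a relative normal crossings compactification, given by stable genus $0$ curves. Since the base has generic characteristic $0$, lisse sheaves are tame along these divisors, and their direct images are lisse on strata and commute with base change, see \cite[Section~4.7]{Ka80}.

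 It follows that $\calP_m$ is the intermediate extension of $\calL[k]$ on its fiber, and that the groups $H^t_c(\A^k,\calP_m)$ form lisse sheaves on $\Conf_d$ with the same geometric monodromy group as over $\C$. For the same reason, the cohomology of $\Conf_d$ with coefficients in tensor constructions on these sheaves, and on representations of $\frakS_d$, can be computed over $\C$. We choose $\xi$ so that the dual of $\calL$ has monodromy~\eqref{E:monodromy}.
\end{remark}

\subsection{Computation of cohomology}

Let us work over $\C$, and place the roots of $m$ in the interior of $Z$.

\begin{lemma}\label{L:exact}
 Let $Q$ be a perverse sheaf on $\C^k$ that is constructible for the arrangement of Remark~\ref{R:comparison}. Then $H^t_c(Z^k,Q) = 0$ for $t \neq 0$. If $m=1$, the same holds with $Z$ replaced by a closed vertical strip, or by its central line, and these two give the same group.
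\end{lemma}

\begin{proof}
 A stratum is a space of $s$ distinct labeled points avoiding the roots of $m$, and its closure is $\C^s$. Let $\jmath$ denote the inclusion of a stratum, and $\calK$ a local system on it. By the definition of perversity, $Q$ is an iterated extension of complexes $\jmath_! \calK[s+r]$ with $r \geq 0$. It is also an iterated extension of complexes $R\jmath_* \calK[s-r]$ with $r \geq 0$. Hence it suffices to show that $H^*_c(Z^s,\jmath_! \calK)$ and $H^*_c(Z^s,R\jmath_* \calK)$ are concentrated in degree $s$.

 The first group is dual to the twisted Borel--Moore homology of the space of labeled configurations in $Z^\circ$. By Bigelow's compression argument \cite[Lemma~3.1]{B04}, \cite[Proposition~3.6]{M20}, which applies to any local system, we may replace $Z^\circ$ by a disjoint union of open arcs. These are rays from the punctures to infinity, or the central line in the case of a strip. Configurations on open arcs form a disjoint union of open $s$-cells, which proves the claim.

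 For the second group, view $Z$ as a closed disc with one boundary arc removed, or two in the case of a strip. A collar of $\partial Z$ shows that $R\jmath_*$ commutes with restriction to $Z^s$. So the group is the cohomology of the configuration space of the punctured disc, relative to configurations meeting the removed arcs. By Poincar\'e--Lefschetz duality, this is the Borel--Moore homology, in degree $2s-*$, of the configuration space of the punctured disc with the complementary arcs removed. This surface is homeomorphic to $Z^\circ$, so the previous paragraph applies.

 Finally, if $m=1$, then the compactly supported direct image of $Q$ under $\operatorname{Re} : \C^k \to \R^k$ is conic. Its cohomology on $[-1,1]^k$ is therefore its stalk at $0$.
\end{proof}

The next proof uses the fact that, at a root of unity, the image of ordinary homology in Borel--Moore homology is truncated to a module over the small quantum group. This mechanism goes back to \cite{BFS98}, see also \cite[Section~2.4.3]{DM22}.

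\begin{proposition}\label{P:Tor}
 Grade $\C[F]/(F^n)$ and $V_1^{\otimes d}$ by $\deg F = \deg v_1 = 1$ and $\deg v_0 = 0$. There is a $B_d$-equivariant isomorphism
 \[
  H^t_c(\A^k,\calP_m)^* \cong \Tor_t^{\C[F]/(F^n)}(\C,V_1^{\otimes d})_k.
 \]
\end{proposition}

\begin{proof}
 Filter $\A^k$ by the number $t$ of distinct positive real parts of roots of $c$. The successive differences are disjoint unions of pieces
 \[
  \mathrm{Sym}^{k_0}(Z) \times \R^t \times \mathrm{Sym}^{k_1}(\R) \times \cdots \times \mathrm{Sym}^{k_t}(\R), \qquad k_0 + \cdots + k_t = k,
 \]
 with $k_1,\ldots,k_t \geq 1$. Consider the three perverse extensions $\jmath_!$, $\jmath_{!*}$, and $R\jmath_*$ of $\calL[k]$. On each piece, they are external products of the corresponding sheaves on the factors. By Lemma~\ref{L:exact}, their compactly supported cohomology on the piece is concentrated in degree $t$, and the group for $\jmath_{!*}$ is the image of the map between the other two.

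 For $\jmath_!$, the dual of the resulting complex is the normalized bar complex of the divided power algebra $\bigoplus_j \C F^{(j)}$ with coefficients in $\calH$. Indeed, a boundary face either merges two adjacent vertical lines, or moves the first line to $\partial Z$. The dual complex for $\calP_m$ is a subcomplex. It is obtained by replacing each tensor factor with the image of ordinary homology, taken relative to the ends of the half-plane or of the strip.

 For the strip, this ordinary homology is spanned by $j$ parallel lines with one point on each. Their image is $F^j = [j]_\xi! \, F^{(j)}$, so we obtain the subalgebra $\C[F]/(F^n)$. For the half-plane, take $k_r$ parallel arcs that come from infinity and turn around the $r$th puncture, with one point on each arc. These classes form a basis, since they pair diagonally, with unit entries, with the Borel--Moore classes on segments joining the punctures to $\partial Z$. Applying Theorem~\ref{T:Martel} in a neighborhood of each ray, we see that the image of such a class is a unit multiple of $F^{k_1}v_0 \otimes \cdots \otimes F^{k_d}v_0$. These vectors span $V_1^{\otimes d}$.

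 The subcomplex is therefore the bar complex computing the stated $\Tor$. Braids act by diffeomorphisms supported in the interior of $Z$, so they act through $V_1^{\otimes d}$.
\end{proof}

The summand $V_j$ in Equation~\eqref{E:tilting} is a copy of $\C[F]/(F^{j+1})$ generated in degree $(d-j)/2$. The differentials in its minimal resolution alternate between $F^{j+1}$ and $F^{n-j-1}$. Its $\Tor$ groups are thus one-dimensional in the bidegrees
\begin{equation}\label{E:bidegrees}
 (t,k) = \left( 2s, \ \tfrac{d-j}{2}+ns \right), \qquad
 (t,k) = \left( 2s+1, \ \tfrac{d+j}{2}+1+ns \right), \qquad s \geq 0,
\end{equation}
and they vanish otherwise.

\subsection{The trace function}

Set
\[
 g^*(m,c) := \sum_{h \text{ monic}, \ h^n \mid c} q^{(n-1)\deg h} g(m,c/h^n),
\]
so that $S_k(m) = \sum_{\deg c = k} g^*(m,c)$. The next proof is a case of Sawin's local-to-global argument \cite{S22}.

\begin{lemma}\label{L:trace}
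 For squarefree $m$, the trace function of $\calP_m$ is $c \mapsto g^*(m,c)$.
\end{lemma}

\begin{proof}
 Let $\gamma(m,c)$ be the trace function. We consider $\gamma$ and $g^*$ over all finite extensions of $\F_q$, composing $\chi$ with the norm and $\psi$ with the trace.

 First, $\gamma$ satisfies the product formula of Lemma~\ref{L:product}. In the notation of that lemma, multiplication of polynomials gives an \'etale map from a neighborhood of the origin in the product of the Weil restrictions of the spaces $\A^{k_\pi}_{\F_\pi}$ to a neighborhood of $c$. On the source, compare the pullback of $\calP_m$ with the external product of the tensor inductions of the sheaves $\calP_{T^{v_\pi}}$. Twist the latter by the Kummer sheaf of the remaining factors of $\Res(c,c')/\Res(c,m)$. These form a unit, whose value at the origin is the product of the norms of the $w_\pi^{-k_\pi}$. The two sheaves agree on a dense open subset, where they have rank one and trace function $g$. Both are intermediate extensions, so they agree everywhere.

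 Next, let $m \in \{1,T\}$. By Proposition~\ref{P:Tor}, the group $H^*_c(\A^k,\calP_m)$ is either zero, or a line in the degree $t$ given by Equation~\eqref{E:bidegrees} with $j=d$. The same holds for the Verdier dual $\mathbb{D}\calP_m$. Scaling the roots contracts $\A^k$ to the point $T^k$, and both sheaves are equivariant for the $n$th power of this action. Hence their ordinary cohomology is their stalk at $T^k$. If the cohomology vanishes, then $\gamma(m,T^k) = 0$.

 Otherwise, the stalk of $\calP_m$ is a line in degree $-t$, with some Frobenius eigenvalue $\alpha$. Since $\calP_m$ is pure of weight $2k$, the upper weight bound for stalks and the lower weight bound for ordinary cohomology give $|\alpha|^2 = q^{2k-t}$. By Gabber's theorem \cite{F02}, the trace function of $\mathbb{D}\calP_m$ is $q^{-2k}\bar{\gamma}$. By duality, the eigenvalue on $H^t_c(\A^k,\calP_m)$ is $q^{2k}/\bar{\alpha} = q^t \alpha$. Therefore
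 \begin{equation}\label{E:local_global}
  \sum_{\deg c = k} \gamma(m,c) = q^t \, \gamma(m,T^k).
 \end{equation}
 By Lemma~\ref{L:series}, the function $g^*$ satisfies the same identity, and $g^*(m,T^k) = 0$ when the cohomology vanishes.

 We now prove $\gamma(m,T^k) = g^*(m,T^k)$ by induction on $k$, over all finite extensions at once. Let $\Delta$ be the difference. We may assume that $k \geq 1$ and that the cohomology is non-zero. Suppose first that $m=1$. The case $k=1$ holds by construction, so assume $k>1$, and hence $t \geq 2$. By the product formula and induction, the two functions agree in degree $k$ except possibly at the $q$ polynomials $(T-z)^k$, where they differ by $\Delta$. Equation~\eqref{E:local_global} gives $q\Delta = q^t\Delta$, so $\Delta = 0$. For $m=T$, the functions then agree except possibly at $T^k$. We get $\Delta = q^t \Delta$ with $t \geq 1$, so again $\Delta=0$. The product formula gives the general case.
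\end{proof}

\begin{proposition}\label{P:model}
 Let $n=5$ or $n \geq 7$, and let $d \geq n$. If $i$ is not admissible, then $\tau(m,i) = 0$ for all $m \in \Conf_d(\F_q)$. If $i$ is admissible, there are a real number $\kappa \neq 0$ and a lisse sheaf $\calV$ on $\Conf_d$, pure of weight $0$, such that
 \[
  \tau(m,i) = \kappa \tr(\Frob_m \mid \calV) \qquad \text{for all } m \in \Conf_d(\F_q).
 \]
 The corresponding representation of $B_d$ is the dual of some $M_{d,j}$, up to a character.
\end{proposition}

\begin{proof}
 Choose $k>d$ with $k \equiv i \pmod n$, large enough to compute $\tau(m,i)$ for all $m \in \Conf_d(\F_q)$. The free module $Q_d$ only contributes to $\Tor_0$, in degrees at most $d$. By Equation~\eqref{E:bidegrees}, the summand $V_j$ contributes in degree $k$ precisely when $d+1-2k \equiv \pm(j+1) \pmod{2n}$. There is no such $j$ if $i$ is not admissible. Otherwise there is exactly one, and it determines a single $t$.

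 In the latter case, the groups $H^t_c(\A^k,\calP_m)$ form a mixed lisse sheaf with the stated monodromy. It is geometrically irreducible by Theorem~\ref{T:FLW}, hence pure by \cite[Th\'eor\`eme~3.4.1]{D80}. Let $\calV$ be its Tate twist of weight $0$. The formula follows from Lemma~\ref{L:trace} and the trace formula.
\end{proof}

\section{Homology of braid groups with Jones coefficients}\label{S:homology}

From now on, $n=5$ or $n \geq 7$. Fix integers $a,b \geq 0$, and set
\[
 W_{d,j} := M_{d,j}^{\otimes a} \otimes (M_{d,j}^*)^{\otimes b},
\]
where $M_{d,j}$ may be twisted by an arbitrary character of $B_d$. If $a \neq b$, let $W^\circ_{d,j} = W_{d,j}$. If $a=b$, let $W^\circ_{d,j}$ be the common kernel of the $a!$ complete contractions. Let $E = \C e \oplus \C \varepsilon$ be the super vector space with $e$ even and $\varepsilon$ odd. The group $B_d$ acts on $E^{\otimes d}$ through $\frakS_d$, and this representation is the exterior algebra of the permutation representation. The goal of this section is the following result.

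\begin{theorem}\label{T:vanishing}
 There exists $C_0 = C_0(n,a,b)$ such that, for all $l \geq 0$, all $d \geq C_0(l+1)$, and all $j$,
 \[
  H_l(B_d; W^\circ_{d,j} \otimes E^{\otimes d}) = 0.
 \]
\end{theorem}

The statement is invariant under automorphisms of $\C$, so we assume that $\calC$ is unitary. We prove stability in Section~\ref{S:stability}, and we compute the stable value in Sections~\ref{S:Koszul} and \ref{S:stable_value}.

\subsection{Coinvariants}

Let $\bar{\calC}$ be the complex conjugate of $\calC$. We work in the semisimple braided category
\[
 \calD := \calC^{\boxtimes a} \boxtimes \bar{\calC}^{\boxtimes b} \boxtimes \mathrm{sVec},
\]
in which we allow infinite direct sums. Set
\[
 X := V_1^{\boxtimes a} \boxtimes \bar{V}_1^{\boxtimes b}, \qquad Y := X \otimes E,
\]
and identify $X$ with $X \otimes e \subset Y$. Then $W_{d,j}$ is one of the multiplicity spaces of $X^{\otimes d}$. A character twist has no effect if $a=b$. If $a \neq b$, it rescales the braiding of $X$ with itself, which does not affect the arguments we use in that case.

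Suppose $a=b$. For $\rho \in \frakS_a$, let
\[
 L_\rho := \bigoplus_{j_1 \equiv \cdots \equiv j_a \bmod 2} V_{j_1} \boxtimes \cdots \boxtimes V_{j_a} \boxtimes \bar{V}_{j_{\rho(1)}} \boxtimes \cdots \boxtimes \bar{V}_{j_{\rho(a)}}.
\]
Up to the order of the factors, this is the Longo--Rehren algebra \cite{LR95} of a fusion subcategory of $\calC^{\boxtimes a}$. It is commutative and separable, see \cite[Section~3]{DMNO13}. Up to non-zero scalars, its multiplication contracts each multiplicity space with its conjugate. It is graded by the common parity of the $j_r$. We define the commutative graded algebra
\[
 L := \bigoplus_{d \geq 0} L_d, \qquad L_d := \bigoplus_{\rho \in \frakS_a} (L_\rho)_{d \bmod 2},
\]
with componentwise product. The diagonal map $X \to L_1$ induces $B_d$-invariant multiplication maps $X^{\otimes d} \to L_d$. The case $a=b=0$ of Theorem~\ref{T:vanishing} is trivial, and we exclude it. If $a \neq b$, we set $L=0$.

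\begin{lemma}\label{L:coinvariants}
 There exists $d_0 \geq 1$ such that, for $d \geq d_0$, the map $X^{\otimes d} \to L_d$ identifies $L_d$ with the coinvariants of the pure braid group.
\end{lemma}

\begin{proof}
 The multiplicity spaces of $X^{\otimes d}$ are $\bigotimes_{r=1}^a M_{d,j_r} \otimes \bigotimes_{r=1}^b \bar{M}_{d,j'_r}$. The pure braid group has finite index, so its closure contains the connected group $\prod_j \mathrm{SU}(M_{d,j})$, by Theorem~\ref{T:FLW}. Take $d$ so large that all dimensions exceed $a+b$. By classical invariant theory, this group has no invariant functionals if $a \neq b$. If $a=b$, a basis of invariant functionals is given by the contractions indexed by those $\rho$ with $j'_r = j_{\rho(r)}$ for all $r$. These are $B_d$-invariant, and they are the components of the map to $L_d$.
\end{proof}

\subsection{Stability}\label{S:stability}

Let $\Gamma = \bigoplus_{p \geq 0} Y^{\otimes p}$, where $Y^{\otimes p}$ has homological degree $p$ and \textit{weight} $p$. It is a coalgebra, whose coproduct is the signed sum of the positive braid lifts of unshuffles. Let $A$ be its cobar construction. The weight $d$ part of $A$ has one copy of $Y^{\otimes d}$ for each of the $2^{d-1}$ compositions of $d$. It is the Fox--Neuwirth complex, so
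\[
 H_l(A)_d = H_l(B_d;Y^{\otimes d}),
\]
and the product is induced by the inclusions $B_d \times B_{d'} \subset B_{d+d'}$, see \cite{ETW17,KS20}. This complex makes sense for any representation of $B_d$, so the identification holds in $\calD$.

Set $R := H_0(A)$. A braid that carries one block of strands across another one, either above it or below it, acts trivially on the homology of $B_{d+d'}$. Consequently,
\begin{equation}\label{E:central}
 \begin{gathered}
  \text{the left and right actions of $R$ on $H_*(A)$ correspond to each other}\\
  \text{under the braiding, and also under the inverse braiding.}
 \end{gathered}
\end{equation}

For a right differential graded $A$-module $M$ and a left $R$-module $N$, we have the usual twisted tensor product $M \otimes \Gamma \otimes N$. The augmentation $A \otimes \Gamma \otimes N \to N$ is a quasi-isomorphism. Filtering by $p$ gives a spectral sequence
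\begin{equation}\label{E:ss}
 E^1_{p,l} = H_l(M) \otimes Y^{\otimes p} \otimes N \Longrightarrow H_{p+l}(M \otimes \Gamma \otimes N).
\end{equation}
Up to sign, its first differential is $\sum_{r=1}^p (-1)^{r-1} (\partial_r^{\mathrm{left}} - \partial_r^{\mathrm{right}})$. The faces move the $r$th factor $Y$ to the left or to the right by positive crossings, and then let it act.

Suppose $a=b$. By Lemma~\ref{L:coinvariants},
\[
 R_d = L_d \otimes \langle e^d, e^{d-1}\varepsilon \rangle \qquad \text{for } d \geq d_0.
\]
Fix an even integer $w \geq d_0$. Let $U : \one \to R_w$ be given by $e^w$ and by the units of all the algebras $L_\rho$. It is central in $H_*(A)$ by~\eqref{E:central}, and $U : R_d \to R_{d+w}$ is an isomorphism for $d \geq d_0$.

The next argument is that of \cite{EVW16}, in the form given by Randal-Williams \cite{RW20}. For $a \neq b$, compare with \cite{ES26}.

\begin{lemma}\label{L:stability}
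 There exists $C_1$ such that the following holds for $d \geq C_1(l+1)$. If $a \neq b$, then $H_l(A)_d = 0$. If $a=b$, then $U : H_l(A)_d \to H_l(A)_{d+w}$ is an isomorphism.
\end{lemma}

\begin{proof}
 If $a \neq b$, let $M = A$ and $w=0$. If $a=b$, let $M$ be the cone of left multiplication by a cycle representing $U$. Set $D = d_0+2w$. Then $R_{\geq D}$ annihilates $H_*(M)$. In the first case, this is because $R_{\geq D}=0$. In the second, $H_l(M)$ is an extension of a kernel of $U$ by a cokernel of $U$, so it is annihilated by $U^2$, and $R_{\geq D} \subset U^2R$.

 Apply~\eqref{E:ss} with the trivial module $N = \one$. The abutment is concentrated in weights at most $w$, and $E^2_{0,l} = H_l(M)/H_l(M)R_{>0}$. Let $w_l$ be the supremum of the weights occurring in $H_l(M)$. Everything in $E^2_{0,l}$ either survives, or is hit from some $E^r_{r,l-r+1}$ with $r \geq 2$. Hence
 \[
  w_l \leq D + \max \Big\{ w, \ \max_{2 \leq r \leq l+1} (w_{l-r+1}+r) \Big\}.
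 \]
 By induction, $w_l \leq (D+2)l + D + w$, which implies both claims.
\end{proof}

This proves Theorem~\ref{T:vanishing} for $a \neq b$. In the rest of this section, we assume $a=b$.

\subsection{The two-sided Koszul complex}\label{S:Koszul}

Set $\Lambda := L/(U-1)$. It is a finite product of algebras isomorphic to the $L_\rho$. It is therefore separable, and its categories of modules and bimodules are semisimple \cite[Proposition~2.7]{DMNO13}. By Lemma~\ref{L:coinvariants}, it is generated by $X$, and
\begin{equation}\label{E:R_bar}
 R/(U-1) = \Lambda \oplus \Lambda \varepsilon, \qquad \varepsilon^2 = 0.
\end{equation}
We regard $\Lambda$ as an $R$-module on which $\varepsilon$ acts by $0$.

Let $\beta$ denote the braiding of $\calD$. For a left $\Lambda$-module $P$ with action $\mu$, set
\[
 \eta_P := \mu \circ (\beta_{P,X} - \beta_{X,P}^{-1}) : P \otimes X \to P, \qquad \loc(P) := \operatorname{coker} \eta_P.
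\]
The map $\eta_P$ compares the two right actions induced by the left one. It is left $\Lambda$-linear and natural in $P$. We say $P$ is \textit{local} if $\eta_P=0$. We say a bimodule is \textit{central} if it comes from a local module in this way, and we write $\cen(B)$ for the largest central quotient of a bimodule $B$. The functors $\loc$ and $\cen$ are additive on semisimple categories, so they are exact. By adjunction, $\cen(P \otimes \Lambda) = \loc(P)$.

\begin{lemma}\label{L:local_part}
 Multiplication induces an isomorphism $\loc(\Lambda \otimes X) \cong \Lambda$.
\end{lemma}

\begin{proof}
 For large $d$, the map $\eta : L_{d-1} \otimes X \otimes X \to L_d \otimes X$ is induced by the action of $\sigma_d - \sigma_d^{-1}$ on $X^{\otimes (d+1)}$, where $\sigma_d$ is the last standard generator of $B_{d+1}$. Its cokernel consists of the coinvariants of the subgroup generated by $B_d$ and $\sigma_d^2$. This subgroup contains the pure braid group, so the cokernel is $L_{d+1}$, by Lemma~\ref{L:coinvariants}. Now set $U=1$.
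\end{proof}

Let $K_p = \Lambda \otimes Y^{\otimes p} \otimes \Lambda$, with the differential described after~\eqref{E:ss}. The next statement is a categorical version of the computation of rack cohomology by Etingof and Gra\~na \cite{EG03}.

\begin{proposition}\label{P:Koszul}
 Multiplying all the factors $\Lambda$ and $X$ induces a quasi-isomorphism from $\cen(K_\bullet)$ to the complex $\Lambda \otimes E^{\otimes \bullet}$ with zero differential.
\end{proposition}

\begin{proof}
 Take the quotient of $K_\bullet$ that identifies the right action with the left one by means of the inverse braiding only. This is the complex of left modules
 \[
  J_p = \Lambda \otimes Y^{\otimes p}, \qquad \mathrm{d}_p = \sum_{r=1}^p (-1)^{r-1} (\partial_r^+ - \partial_r^-).
 \]
 Here $\partial_r^\pm$ moves the $r$th factor to the front by positive, respectively negative, crossings, projects it to $X$, and multiplies it into $\Lambda$. We have $\cen(K_\bullet) = \loc(J_\bullet)$. Under the identification $J_{p+1} = J_p \otimes Y$, the differential reads
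 \begin{equation}\label{E:shift}
  \mathrm{d}_{p+1} = \mathrm{d}_p \otimes \mathrm{id}_Y + (-1)^p \, \eta_{J_p} \circ (\mathrm{id} \otimes \mathrm{pr}),
 \end{equation}
 where $\mathrm{pr} : Y \to X$ is the projection. We use this identity twice.

 First, it shows that $\eta_{J_p}$ sends $(\ker \mathrm{d}_p) \otimes X$ into the image of $\mathrm{d}_{p+1}$. Thus $H_p(J_\bullet)$ is local. Since $\loc$ is exact, $J_\bullet \to \loc(J_\bullet)$ is a quasi-isomorphism.

 Second, the last term of Equation~\eqref{E:shift} vanishes in $\loc(J_p)$. Therefore $H_0(\loc J_\bullet) = \Lambda$, and $\loc(J_{\bullet+1}) = \loc(J_\bullet \otimes Y)$ as complexes. It follows that
 \[
  H_{p+1}(\loc J_\bullet) = \loc \left( H_p(J_\bullet) \otimes Y \right).
 \]
 If multiplication identifies $H_p(J_\bullet)$ with $\Lambda \otimes E^{\otimes p}$, then, by Lemma~\ref{L:local_part}, it identifies the right-hand side with $\Lambda \otimes E^{\otimes (p+1)}$. The claim follows by induction.
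\end{proof}

\subsection{The stable value}\label{S:stable_value}

As in the work of Landesman and Levy \cite{LL25}, we pass from a two-sided complex to the stable homology itself. Let $\Gamma^0$ and $A^0$ be defined like $\Gamma$ and $A$, with $E$ in place of $Y$. Multiplication gives a map of differential graded algebras
\[
 A \to \bigoplus_{d \geq 0} L_d \otimes A^0_d,
\]
and we let $I$ be its kernel. In weights $d \geq d_0$, this map is a split surjection of complexes, by Lemma~\ref{L:coinvariants} and unitarity. The groups in Theorem~\ref{T:vanishing} are sums of multiplicity spaces of $H_l(I)_d$. Property~\eqref{E:central} holds for $H_*(I)$, with the same proof.

\begin{proposition}\label{P:stable_value}
 For every $l$, we have $H_l(I)/(U-1) = 0$.
\end{proposition}

\begin{proof}
 We continue to write $U$ for a representing cycle. For $M = I$, $A$, or $A/I$, let $\mathsf{T}(M)$ be the cone of left multiplication by $U-1$ on $M \otimes \Gamma \otimes \Lambda$. Let $\C$ be the $A^0$-module on which $e$ acts by $1$ and $\varepsilon$ by $0$. The algebra $A$ acts on the left of $(A^0 \otimes \Gamma^0 \otimes \C) \otimes \Lambda$ through $A^0 \otimes \Lambda$, and we let $\mathsf{T}^0$ be the cone of $U-1$ on this complex. We have a short exact sequence and a chain map
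 \[
  0 \to \mathsf{T}(I) \to \mathsf{T}(A) \to \mathsf{T}(A/I) \to 0, \qquad \varphi : \mathsf{T}(A/I) \to \mathsf{T}^0,
 \]
 where $\varphi$ multiplies all the factors $X$ into $\Lambda$. The composite $\mathsf{T}(A) \to \mathsf{T}^0$ is a quasi-isomorphism, since, before taking cones, both sides are compatible resolutions of $\Lambda$.

 Let us keep track of module structures. All four complexes are right $\Lambda$-modules. Since $U$ is central in $R$, there is a map $h$ from $X$ to the degree $1$ part of $A$ whose boundary is the commutator with $U$. Left multiplication by $X$, corrected by $h$, defines a chain map $X \otimes \mathsf{T} \to \mathsf{T}$ on each cone. It preserves the filtration by $p$, and commutes with the maps above. We therefore work in the abelian category of right $\Lambda$-modules $B$ equipped with a right linear map $X \otimes B \to B$. Since $X$ generates $\Lambda$, bimodules form a full subcategory that is closed under subobjects and quotients. Call an object \textit{null} if it has a finite filtration whose quotients are bimodules annihilated by $\cen$. Null objects form a Serre subcategory, which contains no non-zero central bimodule.

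 We claim that $\varphi$ induces an isomorphism in homology modulo null objects. Multiplication by $U-1$ is injective on any module that is a direct sum of weight spaces. Thus the filtration by $p$ gives
 \[
  E^1_{p,l}(\mathsf{T}(M)) = H_l(M)/(U-1) \otimes Y^{\otimes p} \otimes \Lambda.
 \]
 Set $N_l := H_l(A^0)/(e-1)$, which is a module over $\C[\varepsilon]/(\varepsilon^2)$. Then we have $H_l(A/I)/(U-1) = N_l \otimes \Lambda$. Similarly,
 \[
  E^1_{p,l}(\mathsf{T}^0) = H_l(A^0)/(e^w-1) \otimes E^{\otimes p} \otimes \Lambda.
 \]
 On the last bimodule, $X$ acts on the left by $e$ on the first factor and by multiplication on $\Lambda$. Since $X\Lambda = \Lambda$, only the eigenvalue $1$ of $e$ contributes to the central quotient. So, on central quotients of first pages, $\varphi$ is the multiplication map
 \[
  \cen \left( N_l \otimes \Lambda \otimes Y^{\otimes \bullet} \otimes \Lambda \right) \to N_l \otimes E^{\otimes \bullet} \otimes \Lambda.
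 \]
 Both complexes are exact functors of the $\C[\varepsilon]/(\varepsilon^2)$-module $N_l$. The map is a quasi-isomorphism for $N_l\varepsilon$ and for $N_l/N_l\varepsilon$, by Proposition~\ref{P:Koszul}, and hence for $N_l$. Thus $\varphi$ is an isomorphism on second pages modulo null objects, which proves the claim.

 It follows that $H_*(\mathsf{T}(A)) \to H_*(\mathsf{T}(A/I))$ is an isomorphism modulo null objects, so that $H_l(\mathsf{T}(I))$ is null for every $l$. Suppose that $B = H_l(I)/(U-1)$ is non-zero, with $l$ minimal. The spectral sequence and Equation~\eqref{E:R_bar} give
 \[
  H_l(\mathsf{T}(I)) = E^2_{0,l} = B \otimes_R \Lambda = B/B\varepsilon.
 \]
 This is non-zero, because $\varepsilon^2=0$, and it is central by~\eqref{E:central}. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:vanishing}]
 Only the case $a=b$ remains. The proof of Lemma~\ref{L:stability} also applies to $A^0$ and $e^w$. For $d \geq d_0$, the object $H_l(I)_d$ is the kernel of $H_l(A)_d \to L_d \otimes H_l(A^0)_d$. Hence there exists $C_0$ such that $U : H_l(I)_d \to H_l(I)_{d+w}$ is an isomorphism for all $d \geq C_0(l+1)$. For such $d$, the object $H_l(I)_d$ embeds into $H_l(I)/(U-1)$, which vanishes by Proposition~\ref{P:stable_value}.
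\end{proof}

\section{Moments and distribution}\label{S:moments}

In this section, we combine Proposition~\ref{P:model} with Theorem~\ref{T:vanishing}.

\subsection{Main result: Gaussian moments}

\begin{proof}[Proof of Theorem~\ref{T:main}]
 Let $\calV$ and $\kappa$ be given by Proposition~\ref{P:model}, and set $\theta(m) := \tau(m,i)/\kappa$. Since $\calV$ is pure of weight $0$, the trace function of $\calW = \calV^{\otimes a} \otimes (\calV^\vee)^{\otimes b}$ is $\theta^a \bar{\theta}^b$. Take $d$ so large that the rank of $\calV$ exceeds $2K$. The contractions and the dual coevaluations are defined over $\F_q$, and the pairing between them is non-degenerate. Therefore
 \[
  \calW = \Ql^{\, \oplus a! \, \delta_{a,b}} \oplus \calW^\circ,
 \]
 where the monodromy of $\calW^\circ$ is a representation $W^\circ_{d,j}$, with $a$ and $b$ exchanged.

 Let $\Std$ be the standard representation of $\frakS_d$, of dimension $d-1$. For a permutation $x$, the determinant of $1-x$ on $\Std$ is $d$ if $x$ is a $d$-cycle, and $0$ otherwise. The trace formula gives
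 \[
  \sum_{\deg \pi = d} \left( \theta(\pi)^a \overline{\theta(\pi)}^{\,b} - a! \, \delta_{a,b} \right)
  = \frac{1}{d} \sum_{r,l} (-1)^{r+l} \tr \left( \Frob_q \mid H_c^{2d-l}(\Conf_d, \calW^\circ \otimes \wedge^r \Std) \right),
 \]
 where cohomology is taken over $\overline{\F}_q$. By Remark~\ref{R:comparison} and Poincar\'e duality, the group on the right has the same dimension as $H_l(B_d;W^\circ_{d,j} \otimes \wedge^r \Std)$.

 Choose $C_0$ in Theorem~\ref{T:vanishing} that works for all $a,b \leq K$, and assume $d \geq 2C_0$. Since $\wedge^r \Std$ is a direct summand of $E^{\otimes d}$, only degrees $l > d/C_0-1 \geq d/(2C_0)$ contribute. By Deligne's theorem \cite[Th\'eor\`eme~3.3.1]{D80}, the eigenvalues on $H_c^{2d-l}$ have modulus at most $q^{d-l/2}$. The Fox--Neuwirth complex bounds the sum of all the dimensions by $2^{d-1} \cdot 2^{2Kd} \cdot 2^{d-1}$. Since there are at least $q^d/(2d)$ primes of degree $d$, we obtain
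 \[
  \left| \mathbb{E}_d \, \theta^a \bar{\theta}^b - a! \, \delta_{a,b} \right| \leq 2^{(2K+2)d} q^{-d/(4C_0)}.
 \]
 For $q$ large in terms of $n$ and $K$, the right-hand side is at most $q^{-d/(8C_0)}$.

 The case $a=b=1$ gives $\sigma_{d,i}^2 = \kappa^2(1+O(q^{-d/(8C_0)}))$, and in particular $\sigma_{d,i}>0$. The sign of $\kappa$ does not affect the main term, which is non-zero only for $a=b$. Dividing by $\sigma_{d,i}^{a+b}$, we obtain the theorem with $\delta = 1/(16C_0)$, once $C$ is large enough. For squarefree polynomials, we apply the same argument to $\calW^\circ$ alone.
\end{proof}

\subsection{Corollary: a Sato--Tate law}

Let $\nu$ be the standard complex Gaussian measure, that is, the probability measure on $\C$ with density proportional to $e^{-|z|^2}$.

\begin{corollary}\label{C:Sato-Tate}
 Let $n=5$ or $n \geq 7$, let $f : \C \to \R$ be bounded and continuous, and let $\epsilon>0$. There exists $C$ such that, for all $q \geq C$, all $d \geq C$, and every admissible $i$,
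 \[
  \left| \mathbb{E}_d \, f \left( \frac{\tau(\pi,i)}{\sigma_{d,i}} \right) - \int_\C f \, d\nu \right| < \epsilon.
 \]
 Furthermore, given $x \geq 0$, we can choose $C$ so that the proportion of primes of degree $d$ with $|\tau(\pi,i)| > x \, \sigma_{d,i}$ lies within $\epsilon$ of $e^{-x^2}$.
\end{corollary}

\begin{proof}
 Otherwise, there is a sequence of counterexamples along which both $q$ and $d$ tend to infinity. By Theorem~\ref{T:main}, every mixed moment converges along this sequence to the corresponding moment of $\nu$. Since $\nu$ is determined by its moments, the distributions converge weakly to $\nu$. This contradicts the failure of either claim, because the set $\{ |z|>x \}$ has $\nu$-measure $e^{-x^2}$ and its boundary has $\nu$-measure $0$.
\end{proof}

In particular, for a fixed large $q$, the coefficient $\tau(\pi,i)$ is non-zero for a proportion at least $1-\epsilon$ of the primes of every large degree. Moreover, its modulus is far from constant on these primes, in contrast with the cubic case.

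\appendix

\section{Computations with Gauss sums}\label{A:Gauss}

In this appendix, we prove the two classical identities used in Lemma~\ref{L:trace}, compare with \cite{H92,P07}. Let $m$ be squarefree, and write $c = \prod_\pi \pi^{k_\pi}$. For each $\pi \mid c$, let $\F_\pi$ be the residue field, let $z \in \F_\pi$ be the class of $T$, and let $v_\pi \in \{0,1\}$ be the multiplicity of $\pi$ in $m$. Let $w_\pi \in \F_\pi^\times$ be the value at $z$ of $(T-z)^{k_\pi-v_\pi}m/c$. A subscript $\pi$ on $\chi$, $g$, or $g^*$ indicates the corresponding object over $\F_\pi$.

\begin{lemma}\label{L:product}
 We have
 \[
  g(m,c) = \prod_{\pi \mid c} \chi_\pi(w_\pi)^{-k_\pi} \, g_\pi(T^{v_\pi},T^{k_\pi}),
 \]
 and the same formula holds for $g^*$.
\end{lemma}

\begin{proof}
 Identify $\F_q[T]/(c)$ with $\prod_\pi \F_\pi[y]/(y^{k_\pi})$, where $y = T-z$. Then $\res(mf/c)$ is the sum of the traces of the local residues, and $\chi(\Res(c,f)) = \prod_\pi \chi_\pi(f(z))^{k_\pi}$. Dividing the local variable $f$ by the unit $y^{k_\pi-v_\pi}m/c$ gives the formula for $g$. Dividing $c$ by an $n$th power changes each $k_\pi$ by a multiple of $n$, and each $w_\pi$ by an $n$th power. The formula for $g^*$ follows.
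\end{proof}

\begin{lemma}\label{L:series}
 For $m = T^{r-1}$ with $r \in \{1,2\}$, we have
 \[
  \sum_{k \geq 0} g^*(m,T^k) u^k = \frac{1+q^{r-1}G_ru^r}{1-q^{n-1}u^n}, \qquad
  \sum_{k \geq 0} S_k(m) u^k = \frac{1+q^rG_ru^r}{1-q^{n+1}u^n}.
 \]
\end{lemma}

\begin{proof}
 Orthogonality of characters shows that $g(m,T^k)$ is $1$ for $k=0$, is $q^{r-1}G_r$ for $k=r$, and vanishes otherwise. This gives the first identity.

 Write $f_s$ for the coefficient of $T^s$ in $f$. For $k \geq 1$, we have
 \[
  \sum_{\deg c = k} g(m,c) = \sum_{\deg f \leq k-r} \psi(f_{k-r}) \sum_{\deg c = k} \chi(\Res(c,f)).
 \]
 For $r=1$, this is the definition. For $r=2$, the left-hand side is unchanged if we replace $m$ by $T-z$, and averaging over $z \in \F_q$ forces $f_{k-1}=0$.

 By reciprocity, the inner sum is a complete character sum modulo $f$. It vanishes unless $f = \lambda h^n$ with $\lambda \in \F_q^\times$ and $h$ monic, in which case it equals $\chi(\lambda)^k q^{k-\deg h} \phi(h)$, where $\phi$ is the Euler function. Set $p_s := q^{-s} \sum_{\deg h = s} \phi(h)$, so that $p_0 = 1$ and $p_s = q^s-q^{s-1}$ for $s \geq 1$. Summing over $\lambda$, we find that the total is $q^kG_rp_s$ if $k = ns+r$, that it is $q^k(q-1)(p_0+\cdots+p_{s-1}) = q^kp_s$ if $k=ns$, and that it is $0$ otherwise. Therefore
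 \[
  \sum_c g(m,c) u^{\deg c} = (1+q^rG_ru^r) \, \frac{1-q^nu^n}{1-q^{n+1}u^n},
 \]
 which gives the second identity.
\end{proof}

\end{document}
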